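# Efficient Inference for Linear Conditional Moment Inequalities

Claude

*Autonomous unpublished manuscript*

**Abstract.** We derive the power envelope for tests of conditional moment inequalities with linear nuisance parameters, and show that it can be attained. One optimal instrument reduces the continuum of inequalities to a single moment. A t-test that estimates this instrument on a vanishing share of the sample controls size uniformly, without smoothness or constraint qualifications. With $d$ continuous instruments, smoothness $s$ and contact exponent $\gamma$, the test is asymptotically uniformly most powerful if $s\gamma>d$. If $s\gamma\le d$, no such test exists. When the target parameter enters linearly, the test also attains the envelope at every distribution with real-analytic conditional means, whatever the shape of the contact set and whether or not root-$n$ inference is possible. No valid test does so at every infinitely differentiable distribution.

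## 1 Introduction

A conditional moment restriction implies infinitely many unconditional ones, and a researcher must decide which to use. For equalities the answer is classical: Chamberlain (1987) found the optimal instruments, and Newey (1990) showed that estimating them costs nothing asymptotically. Inequalities have lacked such a theory. Andrews, Roth and Pakes (2023, henceforth ARP) develop tractable tests for conditional inequalities that are linear in nuisance parameters. Their tests use a fixed list of instrument functions, and so are generally inconsistent when the instruments are continuous. ARP leave open how to restore consistency and how to choose the moments optimally.

There is reason to doubt that an optimal choice can be implemented. When several inequalities bind, the best test depends on which of them are violated, and data near the null do not reveal this. The literature has therefore compared tests by minimax rates, taking uniform power comparisons to be uninformative (Armstrong, 2014b).

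We show that exact optimality is nonetheless available in the leading cases. With continuous instruments, a parameter value just outside the identified set typically violates the inequalities on a small part of the population. On that part the violation is much larger than $n^{-1/2}$. If the conditional mean is smooth, observations elsewhere reveal where the violation lies and what shape it has. One can use smoothness to find the optimal instrument without relying on it for size control.

We establish four results.

1. **Envelope.** Let $\rho$ be the variance-weighted $L^2$ distance from the conditional moments to the null. No valid test has local power above $\Phi(\sqrt n\rho-z_\alpha)$ (Proposition 1).
2. **Validity.** A t-test with an estimated optimal instrument controls size uniformly under moment conditions alone (Proposition 2).
3. **A sharp threshold.** This test attains the envelope uniformly over a class with smoothness $s$ and contact exponent $\gamma$ whenever $s\gamma>d$, without knowing $s$ or $\gamma$. When $s\gamma\le d$, every valid test has nearly trivial power at some alternatives where the envelope is nearly one (Proposition 3).
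4. **Arbitrary contact sets.** If the target parameter is scalar and enters linearly, the test attains the envelope at every real-analytic distribution (Proposition 4). This covers discrete instruments, degenerate tangencies, and mixtures of equalities and inequalities. Analyticity cannot be replaced by infinite differentiability (Proposition 5).

**Related Literature.** Consistent tests for the full parameter vector are developed by D. Andrews and Shi (2013), Armstrong (2014a), Armstrong and Chan (2016) and Chetverikov (2018); Armstrong (2018) compares their power. When an inequality binds at a quadratic tangency, the best of these guarantees is power against parameter values at distance $(\log n/n)^{2/(4+d)}$ from the identified set. Armstrong (2015) reaches $n^{-2/(4+d)}$, but needs smoothness for validity. We reach that rate with the optimal constant, need no smoothness for validity, and allow nuisance parameters. Chernozhukov, Lee and Rosen (2013) use smoothness to justify coverage. Procedures of that kind face a smaller null, and our bound does not apply to them.

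With finitely many moments, the Gaussian envelope is known (Romano, Shaikh and Wolf, 2014). Rambachan and Roth (2023) show that ARP's conditional test attains it under a linear independence constraint qualification, and Kaido and Santos (2014) obtain efficient estimators under a Slater condition. Our upper bound on power uses the standard least favorable pair argument for a convex null; compare Armstrong and Kolesár (2018).

Choosing a hypothesis on one subsample and testing it on another goes back at least to Cox (1975). Related uses include Luedtke and van der Laan (2016), Ji, Lei and Spector (2023), Lundborg et al. (2024), Marcoux, Russell and Wan (2024) and Bai et al. (2026). Our contact condition is a margin condition, and $s\gamma>d$ is the "super-fast" regime of Audibert and Tsybakov (2007) in classification. These devices are not new. Our contribution is the attainment of the envelope and the description of when it is possible.

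## 2 Linear Conditional Moment Inequalities

### 2.1 Model

We observe $n$ i.i.d. draws from $P$, each containing instruments $Z_i$. The moments are $Y_i(\beta)-X_i(\beta)\delta\in\mathbb R^k$, where $X_i(\beta)$ is a known function of $Z_i$ and $\delta\in\mathbb R^p$ is a nuisance parameter. The first $k_1$ rows are inequalities and the rest are equalities. Define the cones

$$\mathcal K=\{v: v_j\le0\text{ for }j\le k_1,\ v_j=0\text{ for }j>k_1\},\qquad \Lambda=\{\lambda:\lambda_j\ge0\text{ for }j\le k_1\}.$$

We fix a hypothesized value $\beta_0$ and usually suppress it. Let

$$\mu(z)=E[Y|Z=z],\qquad \Sigma(z)=\operatorname{Var}(Y|Z=z),\qquad m_\delta=\mu-X\delta,$$

with $\mu$ and $X$ square integrable. The null is that $\beta_0$ lies in the identified set $B_I(P)$, meaning that $m_\delta(Z)\in\mathcal K$ almost surely for some $\delta$. The case $X=0$ is full-vector inference in an arbitrary conditional moment inequality model.

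Let $\mathcal P_K$ be the set of pairs $(P,\beta_0)$ for which, almost surely, $\Sigma(Z)\succeq I/K$ and $E[|Y-\mu(Z)|^4|Z]\le K$. Fix $\alpha<1/2$ and let $z_\alpha=\Phi^{-1}(1-\alpha)$. A sequence of tests $\phi_n$ is *valid* if, for every $K$,

$$\limsup_{n\to\infty}\ \sup_{(P,\beta_0)\in\mathcal P_K:\ \beta_0\in B_I(P)}E_P[\phi_n]\le\alpha .$$

### 2.2 The Power Envelope

For $m\in\mathbb R^k$ and positive definite $S$, let

$$q(m,S)=\min_{v\in\mathcal K}(m-v)'S^{-1}(m-v)=\max_{\lambda\in\Lambda}\{2\lambda'm-\lambda'S\lambda\}.$$

The maximizer $\lambda=\lambda(m,S)$ satisfies

$$m-S\lambda\in\mathcal K,\qquad \lambda_j(m-S\lambda)_j=0\ \text{ for all }j,\qquad q(m,S)=\lambda'm=\lambda'S\lambda. \tag{1}$$

Let $m^+$ replace the first $k_1$ entries of $m$ by their positive parts. When the eigenvalues of $S$ are bounded above and away from zero, $|\lambda|$, $q^{1/2}$ and $|m^+|$ agree up to constant factors. Define

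$$\rho_\delta=\{E\,q(m_\delta(Z),\Sigma(Z))\}^{1/2},\qquad \rho=\rho(\beta_0)=\inf_\delta\rho_\delta,\qquad \Pi_n=\Phi(\sqrt n\rho-z_\alpha).$$

**Proposition 1.** *Let $(P_n,\beta_n)\in\mathcal P_K$. Suppose that for some $\delta_n$ we have $\sqrt n\rho_{\delta_n}\to M<\infty$ and $\|m^+_{\delta_n}\|_\infty\to0$. Then every valid test satisfies $\limsup_n E_{P_n}[\phi_n]\le\Phi(M-z_\alpha)$.*

Taking $\delta_n$ to be a near-minimizer gives the envelope $\Pi_n$. If $\delta^*$ minimizes $\rho_\delta$, the corresponding *optimal instrument* is

$$g^*(z)=\lambda(m_{\delta^*}(z),\Sigma(z)).$$

It satisfies $E[g^{*\prime}X]=0$, so it eliminates the nuisance parameter. It also satisfies $E[g^{*\prime}Y]=E[g^{*\prime}\Sigma g^*]=\rho^2$, so its signal-to-noise ratio is $\rho$. With a single inequality, $g^*$ is the positive part of the conditional moment divided by its variance.

**Example (intersection bounds).** Suppose that $\beta\le E[Y^U|Z=z]$ for all $z\in[0,1]^d$. Let the right side be smooth, with a unique minimum $\bar\beta$ at an interior point and a positive definite Hessian $H$ there. Let the density of $Z$ and the conditional variance be continuous, with values $f$ and $\sigma^2$ at that point. A Taylor expansion gives

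$$\rho(\bar\beta+t)^2\sim A\,t^{2+d/2},\qquad A=\frac{2(2\pi)^{d/2}f}{\Gamma(3+d/2)\,\sigma^2\sqrt{\det H}} .$$

The envelope at $\beta_0=\bar\beta+xn^{-2/(4+d)}$ therefore converges to $\Phi(\sqrt A\,x^{1+d/4}-z_\alpha)$. The optimal instrument is asymptotically an Epanechnikov kernel centered at the tangency. $\triangle$

## 3 Inference Procedure

Set aside $\lceil n/\log n\rceil$ observations as a pilot sample, and index the rest by $i=1,\dots,N$. Use the pilot to form estimates $\hat\mu$ and $\hat\Sigma\succ0$. Subscript $i$ denotes evaluation at $Z_i$. For arrays $g=(g_i)_{i\le N}$ and $y=(y_i)_{i\le N}$ of $k$-vectors, write

$$\langle g,y\rangle=\frac1N\sum_i g_i'y_i,\qquad \|g\|^2=\frac1N\sum_i g_i'\hat\Sigma_ig_i,\qquad \|g\|_1=\frac1N\sum_{i,j}|g_{ij}|.$$

The admissible instruments are $\mathcal G=\{g: g_i\in\Lambda,\ \sum_ig_i'X_i=0\}$. Define

$$g_\tau(y)=\arg\max_{g\in\mathcal G}\{2\langle g,y\rangle-2\tau\|g\|_1-\|g\|^2\},\qquad V(y)=\|g_0(y)\|. \tag{2}$$

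Let $\tau_n=n^{-1/2}\exp\{(\log n)^{2/3}\}$. The test $\phi_n^*$ has three steps.

**Step 1.** Set $\hat g=g_{\tau_n}(\hat\mu)$.

**Step 2.** This step is used only when $\beta$ is scalar, $Y(\beta)=Y(0)+W\beta$, and $X$ does not depend on $\beta$. Let $\hat w$ be a pilot estimate of $w=E[W|Z]$, with entries truncated at $\pm\log n$. If

$$V(\hat\mu+\tau_n\hat w)-V(\hat\mu)>\tau_n/\log n,$$

replace $\hat g$ by $g_0(\hat\mu+\tau_n\hat w)$.

**Step 3.** Reject if $\hat g\ne0$,

$$\max_i|\hat g_i|\le\frac{(\sum_i|\hat g_i|^2)^{1/2}}{\log n}, \tag{3}$$

and

$$T=\frac{\sum_i\hat g_i'Y_i}{\{\sum_i(\hat g_i'(Y_i-\hat\mu_i))^2\}^{1/2}}>z_\alpha .$$

The penalty in Step 1 stops estimation noise from attracting weight to moments that bind but are not violated. Step 2 handles root-$n$ problems, where the violation is too small to see. It learns the instrument at a value of $\beta$ slightly farther from the identified set. Condition (3) ensures that no single observation dominates $T$.

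## 4 Asymptotic Validity and Efficiency

### 4.1 Size Control

**Proposition 2.** *For any pilot estimators, $\phi_n^*$ is valid. The convergence is uniform in $p$, in $X$, and in the distribution of $Z$.*

The remaining assumptions concern power only. For $s>0$, the Hölder norm of order $s$ bounds the derivatives up to order $\lceil s\rceil-1$ and the Hölder constant, with exponent $s-\lceil s\rceil+1$, of the highest ones.

**Assumption 1.** $Z$ takes values in $[0,1]^d\times\mathcal Z_0$, where $d\ge0$ and $\mathcal Z_0$ is finite. Its density lies between $1/L$ and $L$. Further, $(P,\beta_0)\in\mathcal P_L$, and $\Sigma$ has Hölder norm of order $1/L$ at most $L$.

Smoothness always refers to the continuous coordinates of $Z$. From now on we use the pilot estimators of the following lemma, for both $\mu$ and $w$.

**Lemma 1.** *There are estimators, not depending on $s$ or $L$, such that under Assumption 1 we have $\|\hat\Sigma-\Sigma\|_\infty\to_p0$ and, with probability approaching one, $\|\hat\mu-\mu\|_\infty\le r_n$. Here:*

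*(i) $r_n=n^{-s/(2s+d)+o(1)}$, uniformly over $\mu$ with Hölder norm of order $s$ at most $L$.*

*(ii) $r_n=n^{-1/2}\exp(C\sqrt{\log n})$, uniformly over $\mu$ in a bounded subset of a finite-dimensional space of functions analytic on a neighborhood of $[0,1]^d$.*

### 4.2 Uniformly Most Powerful Tests

Suppose that all rows are inequalities and $d\ge1$. Let $\mathcal D=\{\delta:\rho_\delta\le2\rho\}$. For $s,\gamma>0$, let $\mathcal H(s,\gamma,L)$ consist of the pairs $(P,\beta_0)$ with $\rho>0$ that satisfy Assumption 1 and the following two conditions.

- The function $\mu$, and $m_\delta$ for each $\delta\in\mathcal D$, have Hölder norm of order $s$ at most $L$.
- For all $\delta\in\mathcal D$ and $r\ge0$,

$$P\{\max_j m_{\delta,j}(Z)\ge-r\}\le L\,\{r^\gamma+\rho^{2\gamma/(2+\gamma)}\}. \tag{4}$$

Condition (4) limits the share of the population for which some inequality is violated or nearly binding. It does not restrict the rank of the binding constraints or require $\delta^*$ to be unique. The parameter $\beta$ may be a vector and may enter nonlinearly.

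Quadratic tangencies give $\gamma=d/2$. To see this, suppose each $m_{\delta,j}$ is below a negative constant outside a bounded number of balls. Suppose also that on each ball it is uniformly strongly concave, with bounded Hessian and a maximum near the center. If that maximum is $x$, the ball contributes at most $C(x_++r)^{d/2}$ to the left side of (4), while $\rho_\delta^2\ge c\,x_+^{2+d/2}$. These two bounds give (4).

**Proposition 3.**

*(a) If $s\gamma>d$, then for every $c>0$,*

$$\sup_{(P,\beta_0)\in\mathcal H(s,\gamma,L):\ \sqrt n\rho\ge c}\big|E_P[\phi_n^*]-\Pi_n\big|\to0 .$$

*Uniformly over the same set, no valid test has power above $\Pi_n+o(1)$.*

*(b) Let $s\gamma\le d$ and $\varepsilon>0$, and consider the model with one unrestricted moment and $X=0$. For $L$ large enough, every valid test admits a sequence in $\mathcal H(s,\gamma,L)$ along which*

$$\liminf_n\Pi_n\ge1-\varepsilon\qquad\text{and}\qquad\limsup_n E_{P_n}[\phi_n]\le\alpha+\varepsilon.$$

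*When $s\gamma<d$, the required $L$ does not depend on $\varepsilon$.*

Part (a) is uniform in $P$, so it is not a superefficiency result. For quadratic tangencies the threshold is $s>2$. Smoothness beyond two derivatives does not improve the envelope, but it makes the envelope attainable. In the intersection bounds example, $\phi_n^*$ then has limiting power exactly $\Phi(\sqrt A\,x^{1+d/4}-z_\alpha)$.

### 4.3 Arbitrary Contact Sets

Condition (4) excludes equalities, discrete instruments, and inequalities that bind on sets of positive probability. We now drop it.

**Assumption 2.** The model has the linear form in Step 2, and the following hold.

(i) $\bar\beta=\sup B_I(P)$ is interior to a compact interval $\mathbb B$, and Assumption 1 holds for all $\beta_0\in\mathbb B$.

(ii) For each value of the discrete instrument, $E[Y(0)|Z]$, $w$ and $X$ are real analytic on a neighborhood of $[0,1]^d$.

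(iii) $Xv\in\mathcal K$ almost surely only if $v=0$.

Part (iii) says only that the nuisance values compatible with a given $\beta$ form a bounded set. We impose no Slater condition, no constraint qualification, and no condition on where or how the inequalities bind.

**Proposition 4.** *Let $P$ satisfy Assumption 2.*

*(a) As $t\downarrow0$, either $\rho(\bar\beta+t)/t\to\kappa>0$, or $\rho(\bar\beta+t)=O(t^{1+a})$ for some $a>0$.*

*(b) In both cases, for every $c>0$,*

$$\sup_{\beta_0\in\mathbb B:\ \beta_0>\bar\beta,\ \sqrt n\rho(\beta_0)\ge c}\big|E_P[\phi_n^*]-\Pi_n\big|\to0 .$$

*Uniformly over the same set, no valid test has power above $\Pi_n+o(1)$.*

Part (a) says that inference is possible either at rate root-$n$ or only at a polynomially slower rate. The researcher need not know which. If all rows are equalities, then

$$\kappa^2=\min_vE[(w-Xv)'\Sigma^{-1}(w-Xv)],$$

which is Chamberlain's information bound for $\beta$.

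**Proposition 5.** *Consider the model $E[Y+\beta|Z]\le0$. For every valid test there is an $f\in C^\infty[0,1]$ with $\max f=0$ and the following property. If $Z$ is uniform and $Y|Z\sim N(f(Z),1)$, there are sample sizes $n_l\to\infty$ and hypothesized values $\beta_l\downarrow0$ along which $\Pi_{n_l}\to1$ while $\limsup_l E_P[\phi_{n_l}]\le\alpha$.*

## 5 Implementation

Problem (2) is a convex quadratic program, and the critical value is a normal quantile. Neither a grid over $\delta$ nor resampling is needed. Inverting the test gives a confidence set for $\beta$. In the settings of Propositions 3(a) and 4, this set asymptotically minimizes the probability of covering each false value considered there. For the lower endpoint of the identified set, replace $\beta$ by $-\beta$.

Two cautions apply. First, Proposition 4 holds $P$ fixed. In root-$n$ problems with several binding inequalities, nearby distributions have different optimal instruments, and $\phi_n^*$ can have low power at them. As a safeguard, one may also reject whenever a conventional test with vanishing size rejects. This preserves Propositions 2, 3(a) and 4. Second, we chose $\tau_n$ and the pilot estimators to simplify the proofs, and we have not studied finite-sample tuning.

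## 6 Conclusion

Conditional moment inequalities have an optimal instrument and an associated power envelope. A uniformly valid t-test attains the envelope uniformly when $s\gamma>d$, and at every analytic distribution when the target parameter enters linearly. Both smoothness requirements have matching impossibility results. The case of nuisance parameters whose coefficients must be estimated remains open.

## Appendix A: Proofs

Positive constants $c,C$ may change from line to line. They can depend on the class considered and, in Proposition 4, on $P$. We prove uniform statements along arbitrary sequences, passing to subsequences as needed. We write $P_N$ for the empirical distribution of $Z_1,\dots,Z_N$, and "w.p.a.1" for "with probability approaching one." In power calculations, Lemma 1 lets us assume that the eigenvalues of $\hat\Sigma$ lie in $[1/C,C]$.

### A.1 The Envelope and Size Control

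**Proof of Proposition 1.** Let $g=\lambda(m_{\delta_n},\Sigma)$, so that $\|g\|_\infty\to0$, and let $U=Y-\mu$. Choose $b_n\to\infty$ with $b_n\|g\|_\infty\to0$. Let $\tilde U$ be $U1\{|U|\le b_n\}$ minus its conditional mean. By the fourth moment bound, both $\Gamma=E[U\tilde U'|Z]$ and $\operatorname{Var}(\tilde U|Z)$ equal $\Sigma+o(1)$, uniformly in $Z$. Set

$$\chi=\tilde U'\Gamma^{-1}\Sigma g,\qquad dQ_n=(1-\chi)\,dP_n .$$

Since $E[\chi|Z]=0$ and $\|\chi\|_\infty\to0$, $Q_n$ is eventually a probability distribution with the same marginal for $Z$, and $(Q_n,\beta_n)\in\mathcal P_{2K}$. Its conditional mean is $\mu-\Sigma g$. By (1), $m_{\delta_n}-\Sigma g\in\mathcal K$, so $Q_n$ satisfies the null.

Moreover, $nE\chi^2=(1+o(1))nE[g'\Sigma g]\to M^2$. A Taylor expansion and the Lindeberg theorem show that under $P_n$,

$$\sum_{i=1}^n\log(1-\chi_i)\to_d N(-M^2/2,M^2).$$

By Le Cam's first and third lemmas, $P_n$ and $Q_n$ are mutually contiguous, and the limit under $Q_n$ is $N(M^2/2,M^2)$. The Neyman–Pearson lemma bounds the limiting power of any asymptotically level-$\alpha$ test of $Q_n$ against $P_n$ by $\Phi(M-z_\alpha)$. $\square$

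**Proof of Proposition 2.** Condition on the pilot sample and on $Z_1,\dots,Z_N$. This fixes $\hat g$, which we may assume is nonzero and satisfies (3). Rescale it so that $\sum_i\hat g_i'\Sigma_i\hat g_i=1$. Then $\sum_i|\hat g_i|^2\le K$ and $\max_i|\hat g_i|^2\le K/\log^2n$.

The variables $\xi_i=\hat g_i'(Y_i-\mu_i)$ are independent and centered, with $\sum_iE\xi_i^2=1$ and $\sum_iE\xi_i^4\le K^3/\log^2n$. Hence $\sum_i\xi_i\to_dN(0,1)$ and $\sum_i\xi_i^2\to_p1$, uniformly.

Let $b_i=\hat g_i'(\mu_i-\hat\mu_i)$ and $B^2=\sum_ib_i^2$. The sum $\sum_ib_i\xi_i$ has variance at most $B^2\max_iE\xi_i^2=o(1)B^2$. The squared denominator of $T$ is therefore

$$1+o_p(1)+o_p(1)B+B^2\ \ge\ 1+o_p(1). \tag{5}$$

Under the null, $\sum_i\hat g_i'\mu_i=\sum_i\hat g_i'(\mu_i-X_i\delta)\le0$. The numerator is thus at most $\sum_i\xi_i$, and size control follows. $\square$

If $\hat\mu$ is uniformly consistent, then $B\to_p0$ in (5). The same argument then gives the following criterion for efficiency.

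**Lemma A.1.** *Suppose that $\sqrt n\rho\ge c$, that $\hat\mu$ and $\hat\Sigma$ are uniformly consistent, that (3) holds w.p.a.1, and that*

$$\langle\hat g,\mu\rangle/\|\hat g\|\ge(1-o_p(1))\rho. \tag{6}$$

*Then $E[\phi_n^*]\ge\Pi_n-o(1)$.*

### A.2 The Sample Program

**Lemma A.2.** *(i) We have*

$$V(y)=\max_{u\in\mathcal G,\ \|u\|\le1}\langle u,y\rangle=\min_\delta\{P_N\,q(y-X\delta,\hat\Sigma)\}^{1/2},$$

*and $g_0(y)_i=\lambda(y_i-X_i\delta,\hat\Sigma_i)$ for a minimizing $\delta$.*

*(ii) $g_\tau(y)=g_0(y+e)$ for some array $e$ with entries bounded by $\tau$.*

*(iii) $\|g_\tau(y)\|=\max_{u\in\mathcal G,\|u\|\le1}\{\langle u,y\rangle-\tau\|u\|_1\}$. If $g_\tau(y)\neq0$, the maximum is attained at $g_\tau(y)/\|g_\tau(y)\|$.*

**Proof of Lemma A.2.** Problem (2) is strictly concave with linear constraints, so Lagrange multipliers exist. Take $2\delta$ to be the multiplier on the constraint $\langle g,X\rangle=0$, and $-e/\tau$ to be the subgradient of the absolute value in the first-order conditions. This gives (ii) and the statements involving $\delta$. Writing $g=xu$ with $\|u\|=1$ and maximizing over $x\ge0$ gives the rest. $\square$

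In particular, $V$ is convex and $|V(y+e)-V(y)|\le C\|e\|_\infty$.

We next compare sample and population. Let $\ell_n=(\log n/n)^{1/2}$. Let $f$ range over the span $\mathcal F$ of $\mu$, the columns of $X$ and, in Proposition 4, $w$. Consider the sets

$$\{q(f,\Sigma)>x\},\qquad\{\max_jf_j\ge x\},\qquad\{|f_j|\le x\},$$

possibly intersected with a value of the discrete instrument. They are given by fixed semialgebraic formulas in the parameters and the values of $(\mu,w,X,\Sigma)$. Their VC dimension is therefore bounded (Stengle and Yukich, 1989). The Vapnik–Chervonenkis relative deviation inequalities (Boucheron, Bousquet and Lugosi, 2005, Theorem 5.1) imply that w.p.a.1, simultaneously for all these sets $A$,

$$|P_N(A)^{1/2}-P(A)^{1/2}|\le C\ell_n. \tag{7}$$

Write the mean of $q$ as the integral of its tail probabilities over $0\le x\le C\|f^+\|_\infty^2$. Minkowski's inequality then gives, for all $f\in\mathcal F$,

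$$\big|\{P_Nq(f,\Sigma)\}^{1/2}-\{Pq(f,\Sigma)\}^{1/2}\big|\le C\ell_n\|f^+\|_\infty. \tag{8}$$

Finally, suppose $f$ has bounded Hölder norm of order $s$, and let $s'=\min(s,1)$. Then $|f^+|\ge\|f^+\|_\infty/2$ on a set of probability at least $c\|f^+\|_\infty^{d/s'}$. Hence

$$\|f^+\|_\infty\le C\{Pq(f,\Sigma)\}^{\zeta/2},\qquad \zeta=\frac{2s'}{2s'+d}. \tag{9}$$

**Lemma A.3.** *Suppose $\sqrt n\rho\ge c$ and $\|m_\delta^+\|_\infty\le C\rho^\zeta$ for all $\delta\in\mathcal D$. Then $V(\mu)/\rho\to_p1$, and w.p.a.1 every minimizer in the definition of $V(\mu)$ lies in $\mathcal D$.*

**Proof of Lemma A.3.** We have $\ell_n\rho^{\zeta-1}\le Cn^{-\zeta/2}\sqrt{\log n}\to0$. By (8) and consistency of $\hat\Sigma$, the sample criterion equals $\rho_\delta+o_p(\rho)$ uniformly on $\mathcal D$.

Choose $\delta^\circ$ with $\rho_{\delta^\circ}\le(1+1/n)\rho$. The segment from $\delta^\circ$ to any $\delta\notin\mathcal D$ contains a point where the population criterion equals $2\rho$. W.p.a.1, the sample criterion at every such point exceeds its value at $\delta^\circ$. By convexity, so does its value at $\delta$. $\square$

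### A.3 Uniform Efficiency

**Proof of Proposition 3(a).** By (9), the conditions of Lemma A.3 hold. When $\sqrt n\rho$ is bounded, (9) also verifies the conditions of Proposition 1, which gives the upper bound on power. When $\sqrt n\rho\to\infty$, that bound is trivial. It remains to verify (3) and (6).

By Lemmas 1 and A.2, w.p.a.1 we have $\hat g=g_0(\mu+e)$ with entries of $e$ bounded by $r=n^{-s/(2s+d)+o(1)}$. This holds whether or not Step 2 changes the instrument.

Let $g=g_0(\mu)$, and let $\delta$ and $\hat\delta$ be the minimizers associated with $g$ and $\hat g$. Define

$$v=m_\delta-\hat\Sigma g,\qquad \hat v=m_{\hat\delta}+e-\hat\Sigma\hat g.$$

By (1), both are nonpositive and $\langle g,v\rangle=\langle\hat g,\hat v\rangle=0$. Subtract the two definitions and take the inner product with $\hat g-g$, which is orthogonal to $X$:

$$\|\hat g-g\|^2=\langle\hat g-g,e\rangle+\langle g,\hat v\rangle+\langle\hat g,v\rangle .$$

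Since $\langle g,\hat v\rangle\le0$,

$$\|\hat g-g\|^2+\tfrac12|\langle\hat g,v\rangle|\le\langle\hat g-g,e\rangle+\tfrac12\langle\hat g,v\rangle .$$

If $\max_jm_{\delta,j}(Z_i)<-2r$, then $g_i=0$ and $v_i=m_\delta(Z_i)$, so observation $i$ contributes a nonpositive amount to the right side. Let $\pi_N$ be the share of the other observations, and apply the Cauchy–Schwarz inequality to them. With $\epsilon=Cr\sqrt{\pi_N}$, we obtain

$$\|\hat g-g\|\le\epsilon,\qquad|\langle\hat g,v\rangle|\le2\epsilon^2. \tag{10}$$

By Lemma A.3, $\delta\in\mathcal D$ w.p.a.1. Then (4), (7) and $\rho\ge cn^{-1/2}$ give

$$\epsilon/\rho\le C\big\{(rn^{1/(2+\gamma)})^{1+\gamma/2}+rn^{1/(2+\gamma)}+r\sqrt{\log n}\big\}.$$

The condition $s\gamma>d$ is equivalent to $s/(2s+d)>1/(2+\gamma)$. So $\epsilon/\rho$ is bounded by a negative power of $n$.

Now $\|g\|/\rho\to_p1$, and (10) gives

$$\langle\hat g,\mu\rangle=\langle\hat g,\hat\Sigma g\rangle+\langle\hat g,v\rangle\ge\|g\|^2-\epsilon\|g\|-2\epsilon^2 .$$

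This proves (6). Also $\max_i|\hat g_i|\le C\rho^\zeta+C\sqrt N\epsilon$, so

$$\frac{\max_i|\hat g_i|}{(\sum_i|\hat g_i|^2)^{1/2}}\le Cn^{-\zeta/2}+C\epsilon/\rho .$$

This proves (3), and Lemma A.1 completes the proof. $\square$

### A.4 Impossibility Results

Both lower bounds use the standard mixture argument (Ingster and Suslina, 2003).

**Lemma A.4.** *Let $Z$ be uniform. Let the moment be conditionally $N(f(Z),1)$ under $Q$, and $N(f(Z)+\psi_j(Z),1)$ under $P_j$, for $j=1,\dots,J$. Suppose the $\psi_j$ have disjoint supports, $nE\psi_j^2=M^2$, and $\|\psi_j\|_\infty\to0$. Then for any test,*

$$\min_jE_{P_j}[\phi_n]\le E_Q[\phi_n]+(e^{M^2}/J)^{1/2}+o(1).$$

**Proof of Lemma A.4.** The likelihood ratios satisfy $E_Q[L_jL_{j'}]=(Ee^{\psi_j\psi_{j'}})^n$. This equals one if $j\ne j'$ and tends to $e^{M^2}$ otherwise. The average $\bar L$ thus has variance at most $e^{M^2}/J+o(1)$ under $Q$. Apply the Cauchy–Schwarz inequality to $E_Q[\phi_n(\bar L-1)]$. $\square$

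**Proof of Proposition 3(b).** Choose $M$ with $\Phi(M-z_\alpha)\ge1-\varepsilon$, and an integer $J$ with $e^{M^2}/J^d\le\varepsilon^2$. Let $\omega=d/\gamma\ge s$, and define $h$ by $h^{2\omega+d}=M^2/n$. The function

$$f(z)=-\sum_{l=1}^d(z_l-h)_+^\omega$$

satisfies the null, vanishes on $[0,h]^d$, and has bounded Hölder norm of order $s$.

Divide $[0,h]^d$ into $J^d$ equal cubes with lower corners $z^{(j)}$. Let $\psi\ge0$ be smooth and supported inside the unit cube, with $\int\psi^2=1$. Set

$$\psi_j(z)=h^\omega J^{d/2}\,\psi\big(J(z-z^{(j)})/h\big).$$

Under $f+\psi_j$ we have $\rho^2=E\psi_j^2=M^2/n$. The left side of (4) is at most $(h+r^{1/\omega})^d\le2^d(\rho^{2\gamma/(2+\gamma)}+r^\gamma)$. The Hölder norm of $\psi_j$ is at most $Ch^{\omega-s}J^{s+d/2}$. This tends to zero if $s\gamma<d$ and is constant if $s\gamma=d$. All these alternatives therefore belong to $\mathcal H(s,\gamma,L)$ for $L$ as in the statement. Lemma A.4 gives the result. $\square$

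**Proof of Proposition 5.** We construct smooth functions $f_l\le0$ that vanish on nested closed intervals $I_l$, starting from $f_1=0$ and $I_1=[0,1]$.

At stage $l$, choose $J\ge l^2e^{l^2}$. Take smooth functions $b_1,\dots,b_J$ with values in $[0,1]$ that are translates of one another, have disjoint supports in $I_l$, and each equal one on a closed interval. For a sample size $n$, let $t=l/(nEb_1^2)^{1/2}$.

Consider testing $\beta_0=t$. If $E[Y|Z]=f_l-t$, the null holds. If $E[Y|Z]=f_l-t(1-b_j)$, the conditional moment is $f_l+tb_j$, and $\sqrt n\rho=l$. By validity and Lemma A.4, for every large $n$ there is a $j$ against which power is at most $\alpha+2/l$.

Fix such an $n=n_l$ and $j$. Set $\beta_l=t$ and $f_{l+1}=f_l-t(1-b_j)$, and let $I_{l+1}$ be an interval on which $b_j=1$. Take $n_l>n_{l-1}$ (with $n_0=1$) so large that $\beta_l$ is decreasing to zero and the $C^l$ norm of $f_{l+1}-f_l$ is at most $2^{-l}/n_{l-1}$.

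Then $f=\lim_l f_l$ is smooth and nonpositive, and it vanishes on $\bigcap_lI_l\neq\emptyset$. Also $\|f-f_{l+1}\|_\infty\le2^{-l}/n_l$. Replacing $f_{l+1}$ by $f$ therefore changes $\sqrt{n_l}\rho$ by $o(1)$, and changes the law of the sample by $o(1)$ in total variation. $\square$

### A.5 Analytic Distributions

Assumption 2(iii) and compactness of the unit sphere give

$$\rho_\delta\ge c|\delta|-C \tag{11}$$

uniformly over $\beta_0\in\mathbb B$. Hence the infimum over $\delta$ is attained and $\bar\beta\in B_I(P)$. Let $m_0$ be the conditional moment at $\bar\beta$ and a compatible nuisance value, so that $m_0\in\mathcal K$ everywhere. After translating $\delta$, the conditional moment at $\beta_0=\bar\beta+t$ is $m_0+tw-X\delta$. The space $\mathcal F$ is now spanned by $m_0$, $w$ and the columns of $X$.

A *block* $b$ consists of a row $j$ and a value of the discrete instrument. For a vector-valued function $f$, let $f_b$ equal $f_j$ when the discrete instrument takes that value. Events involving $f_b$ are understood to require that value. Let $\|f\|_b$ be the supremum of $|f_b|$, and let $J$ be the number of blocks. The next lemma is a standard sublevel estimate (compare Kleinbock and Margulis, 1998).

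**Lemma A.5.** *There are $C$ and $\theta\in(0,1]$ such that $P\{|f_b|\le x\|f\|_b\}\le Cx^\theta$ for all $x>0$, all blocks $b$, and all $f\in\mathcal F$ with $\|f\|_b>0$.*

**Proof of Lemma A.5.** Normalize $\|f\|_b=1$, so that $f_b$ ranges over a compact set of nonzero analytic functions. At each point $z$, some directional derivative of $f_b$ of some order $l\ge0$ is nonzero. It stays bounded away from zero for nearby $(f_b,z)$.

If $l=0$, the sublevel set is locally empty for small $x$. If $l\ge1$, we use the fact that $|\varphi^{(l)}|\ge c$ on an interval implies that $\{|\varphi|\le x\}$ has length at most $C_l(x/c)^{1/l}$ (Carbery, Christ and Wright, 1999). Fubini's theorem, a finite subcover and the bounded density complete the proof. $\square$

The following lemma is the key step. It controls the optimal instrument without a constraint qualification, by separating the blocks on which the fitted moment is nearly zero from the rest.

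Let $\nu$ be $P$, or $P_N$ on the event (7). Let $S(\cdot)$ be a weight matrix with eigenvalues in $[1/C_0,C_0]$. Define inner products and norms using $\nu$ and $S$.

**Lemma A.6.** *Fix $C_0$ and $\bar a\in(0,1/4]$. There are $a,c,C>0$ such that the following holds for all sufficiently small $t>0$. Let $f=m_0+tw-X\delta$ and $g=\lambda(f+e,S)$, and suppose $\int g'X\,d\nu=0$. Let $\eta\in(0,t]$ satisfy $\|g\|+\|e\|_\infty\le C_0\eta$, with $\eta\ge\ell_n^2$ if $\nu=P_N$. Then:*

*(i) $\langle g,m_0\rangle\ge-C\|g\|\,t\,\eta^a$.*

*(ii) If $e=0$ and $\eta^{1-\bar a}\le ct$, then $\|g\|_1\le C\eta^{1+a/2}$.*

**Proof of Lemma A.6.** Let $a=\bar a(\theta/8)^{J+1}$ and $R_l=\eta^{-a(8/\theta)^l}$ for $l=0,\dots,J+1$. At least one of the $J+1$ intervals $(R_l,R_{l+1}]$ contains none of the $J$ numbers $\|f\|_b/\eta$. Let $R$ be its left endpoint, so that $\eta^{-a}\le R\le\eta^{-\bar a}$. Let $\mathcal S$ be the set of blocks with $\|f\|_b\le\eta R$. Every other block has $\|f\|_b>\eta R^{8/\theta}$.

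*The instrument rarely uses blocks outside $\mathcal S$.* Let $A$ be the event that $g_b\ne0$ for some $b\notin\mathcal S$. By (1), $g_b\neq0$ implies $|f_b|\le C(|g|+\eta)$. For $b\notin\mathcal S$, therefore,

$$\nu\{g_b\ne0\}\le\nu\{|g|>\eta R^{4/\theta}\}+\nu\{|f_b|\le C\eta R^{4/\theta}\}.$$

Bound the first term by Chebyshev's inequality and the second by Lemma A.5. If $\nu=P_N$, also use (7) and $\ell_n^2\le\eta\le R^{-4}$. This gives $\nu(A)\le CR^{-4}$, and so

$$\int_A|g|\,d\nu\le C\|g\|R^{-2}. \tag{12}$$

*Linear algebra on $\mathcal S$.* Restrict all functions to the blocks in $\mathcal S$ and use the supremum norm. Let $\mathcal X$ be the span of the restricted columns of $X$. Because there are finitely many possible sets $\mathcal S$, two facts hold with uniform constants. The distances of $m_0$ and $w$ from $\mathcal X$ are each either zero or bounded below. And every element of $\mathcal X$ equals $X\delta'$ for some $\delta'$ with $|\delta'|$ at most $C$ times the element's norm.

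The restriction of $f$ has norm at most $\eta R\le t^{3/4}$. So $m_0$ is within $Ct^{3/4}$ of $\mathcal X$, which for small $t$ forces $m_0\in\mathcal X$.

*Part (i).* It follows that $f-tw=X\delta'$ on $\mathcal S$, with $|\delta'|\le C(t+\eta R)$. The function $f-tw-X\delta'$ differs from $m_0$ by a combination of the columns of $X$. Its product with $g$ vanishes outside $A$. Therefore

$$\langle g,m_0\rangle=\int_Ag'(f-tw-X\delta')\,d\nu .$$

By (1), $g'f\ge-|g||e|$. Using (12) and $\eta\le t$,

$$\langle g,m_0\rangle\ge-C(t+\eta R)\|g\|R^{-2}\ge-C\|g\|\,t/R .$$

*Part (ii).* Now $w$ is within $\eta R/t\le c$ of $\mathcal X$, which for small $c$ forces $w\in\mathcal X$. Hence $f=X\delta''$ on $\mathcal S$, with $|\delta''|\le C\eta R$. Outside $A$, (1) gives $g'Sg=g'f=g'X\delta''$. By orthogonality and (12),

$$\int_{A^c}g'Sg\,d\nu=-\int_Ag'X\delta''\,d\nu\le C\eta^2/R .$$

Combining this with (12) gives $\|g\|_1\le C\eta R^{-1/2}\le C\eta^{1+a/2}$. $\square$

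**Proof of Proposition 4(a).** Let $\bar\rho(t)$ be the distance at $\bar\beta+t$, computed with the variance at $\bar\beta$. It is convex and Lipschitz, vanishes at zero, and is positive for $t>0$. The conditional variance is quadratic in $\beta$ with bounded coefficients. Hence $\rho(\bar\beta+t)/\bar\rho(t)$ is bounded above and away from zero, and tends to one as $t\downarrow0$. By convexity, $\kappa=\lim_{t\downarrow0}\bar\rho(t)/t\ge0$ exists.

Let $u$ be the optimal instrument for $\bar\rho(t)$, scaled to have norm one. The first-order condition for $\delta$ gives $E[u'X]=0$. So for every $t'$ we have $\bar\rho(t')\ge\langle u,m_0+t'w\rangle$, with equality at $t'=t$. Apply Lemma A.6(i) with $\nu=P$, $e=0$ and $\eta=t$:

$$2\bar\rho(t/2)\ge\bar\rho(t)+\langle u,m_0\rangle\ge\bar\rho(t)-Ct^{1+a}.$$

Divide by $t$ and sum over $t,t/2,t/4,\dots$ to obtain

$$\kappa t\le\bar\rho(t)\le\kappa t+Ct^{1+a}. \tag{13}$$

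This proves (a). $\square$

**Proof of Proposition 4(b).** Take any sequence $\beta_0=\bar\beta+t$ in $\mathbb B$ with $t=t_n>0$ and $\sqrt n\rho\ge c$. Write $\tau=\tau_n$ and $V(t')=V(m_0+t'w)$. The function $V(\cdot)$ is convex, and $V(0)=0$. By Lemma 1(ii), the pilot errors are at most $r_n=o(\tau/\log n)$ w.p.a.1. Therefore

$$V(\hat\mu+\tau\hat w)-V(\hat\mu)=V(t+\tau)-V(t)+o_p(\tau/\log n). \tag{14}$$

By (11), near-minimizing values of $\delta$ are bounded, so (9) holds for them with $s=1$. Proposition 1 then gives the upper bound on power, and Lemma A.3 gives $V(t)/\rho\to_p1$. If $t\to0$, the same lemma gives $V(t')/\bar\rho(t')\to_p1$ for any $t'\to0$ with $\sqrt n\bar\rho(t')$ bounded away from zero.

Let $\hat u=\hat g/\|\hat g\|$. We verify (6) in three cases.

*Case 1: $\rho/\tau\to\infty$.* Either candidate instrument equals $g_0(\mu+e)$ with $\|e\|_\infty\le C\tau$. Hence

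$$\langle\hat u,\mu\rangle\ge V(\mu+e)-C\tau\ge V(t)-C\tau=(1-o_p(1))\rho .$$

*Case 2: $\rho=O(\tau)$ and $\kappa>0$.* Here $t=O(\tau)$ and $\rho=(\kappa+o(1))t$. By convexity,

$$V(t+\tau)-V(t)\ge V(\tau)=(\kappa+o_p(1))\tau.$$

By (14), Step 2 replaces the instrument w.p.a.1. Thus $\hat g=g_0(m_0+t'w+e)$, with $t'=t+\tau$ and $\|e\|_\infty\le Cr_n$. Lemma A.6(i) with $\eta=t'$ gives

$$\langle\hat u,m_0\rangle\ge-C\tau^{1+a}=-o(n^{-1/2}).$$

Since $\langle\hat u,m_0\rangle\le0$, we also have

$$t'\langle\hat u,w\rangle\ge\langle\hat u,m_0+t'w\rangle\ge V(t')-Cr_n=(\kappa-o_p(1))t' .$$

Together these give $\langle\hat u,m_0+tw\rangle\ge(\kappa-o_p(1))t-o(n^{-1/2})$, which is (6).

*Case 3: $\rho=O(\tau)$ and $\kappa=0$.* Here $t\to0$. For $t'\in\{t,t+\tau\}$, let $u_{t'}$ be $g_0(m_0+t'w)$ scaled to have norm one, and let $\eta=V(t')$. Let $a_1$ be the exponent in (13). W.p.a.1,

$$cn^{-1/2}\le\eta\le C\min\{\tau,(t')^{1+a_1}\}.$$

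Choose $\bar a$ so that $(1+a_1)(1-\bar a)>1$. Then Lemma A.6(ii) applies and gives $\|u_{t'}\|_1\le C\tau^{a/2}$. By Lemma A.2(i),

$$V(t+\tau)-V(t)\le\tau\langle u_{t+\tau},w\rangle\le C\tau^{1+a/2}.$$

By (14), Step 2 leaves the instrument unchanged w.p.a.1. Using $r_n\le\tau$ and Lemma A.2(iii),

$$\langle\hat u,\mu\rangle\ \ge\ \langle\hat u,\hat\mu\rangle-\tau\|\hat u\|_1\ =\ \|\hat g\|\ \ge\ \langle u_t,\hat\mu\rangle-\tau\|u_t\|_1\ \ge\ V(t)-2\tau\|u_t\|_1 .$$

Since $\tau^{1+a/2}=o(n^{-1/2})$, this is (6).

*Condition (3).* In all three cases, w.p.a.1 we have $cn^{-1/2}\le\|\hat g\|\le C$ and $\hat g=\lambda(m_{\hat\delta}+e,\hat\Sigma)$ with $\|e\|_\infty\le C\tau$. By (8),

$$\rho_{\hat\delta}\le C(\|\hat g\|+\tau)+C\ell_n(1+|\hat\delta|).$$

With (11), this shows that $\hat\delta$ is bounded. Since $\ell_n\le\tau$, it follows that $\rho_{\hat\delta}\le C(\|\hat g\|+\tau)$. By (9), $\max_i|\hat g_i|\le C(\|\hat g\|+\tau)^\zeta$. Hence

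$$\frac{\max_i|\hat g_i|}{(\sum_i|\hat g_i|^2)^{1/2}}\le C(n^{-\zeta/2}+\tau^\zeta)=o(1/\log n).$$

Lemma A.1 completes the proof. $\square$

## Appendix B: Pilot Estimation

**Proof of Lemma 1.** The estimator of $\mu$ combines piecewise polynomial regression, a median across subsamples, and the bandwidth rule of Lepski (1990). Treat each coordinate and each value of the discrete instrument separately.

Let $\Omega_n=\exp(\sqrt{\log n})$ and $j_n=\lceil\sqrt{\log n}\rceil$. Split the pilot into $G=\lceil\log^2n\rceil$ groups of size $n_g\asymp n/\log^3n$. For each dyadic $h\le1$ with $nh^d\ge\Omega_n$, partition $[0,1]^d$ into cubes of side $h$. If $d=0$, use only $h=1$. Within each group and cube, fit by least squares a polynomial of degree at most $j_n$ in each variable. Let $\hat\mu_h$ be the pointwise median across groups. Let $B(h)$ be the smallest uniform error with which such piecewise polynomials approximate $\mu$.

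Fix a group and a cube. The vector $\Psi$ of tensor Legendre polynomials, orthonormal for the uniform law on the cube, satisfies $|\Psi|\le(j_n+1)^d$. Divide all sums by $n_gh^d$. The Gram matrix then has a mean with eigenvalues in $[1/L,L]$, and mean squared deviation at most $L(j_n+1)^{4d}/(n_gh^d)\to0$. The cross product of $\Psi$ with the residual from the best approximant has second moment at most $C(j_n+1)^{2d}\{B(h)^2+(n_gh^d)^{-1}\}$.

Since $\Omega_n$ dominates every power of $\log n$, Chebyshev's inequality shows that with probability at least $3/4$, the uniform error on the cube is at most

$$\Omega_n\{B(h)+(nh^d)^{-1/2}\}.$$

By Hoeffding's inequality, the median obeys the same bound except with probability $e^{-G/8}$. There are $O(n)$ cubes in total, so w.p.a.1 the bound holds for all of them.

Let $\sigma(h)=\Omega_n(nh^d)^{-1/2}$. Let $\hat h$ be the largest $h$ such that $\|\hat\mu_h-\hat\mu_{h'}\|_\infty\le4\sigma(h')$ for all $h'<h$ in the grid, and set $\hat\mu=\hat\mu_{\hat h}$. Suppose $h_*$ satisfies $B(h_*)\le(nh_*^d)^{-1/2}$. Since $B$ is monotone, $\|\hat\mu_h-\mu\|_\infty\le2\sigma(h)$ for all $h\le h_*$. Hence $\hat h\ge h_*$ and $\|\hat\mu-\mu\|_\infty\le6\sigma(h_*)$.

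In case (i), Taylor's theorem gives $B(h)\le Ch^s$ once $j_n\ge s$, so we may take $h_*\asymp n^{-1/(2s+d)}$. In case (ii), it gives $B(h)\le C(Ch)^{j_n}$ for small $h$, so we may take $h_*\asymp\Omega_n^{-1}$. These choices yield the stated rates. The argument uses only bounded conditional variances, so it also applies to $\hat w$.

Finally, let $\hat\Sigma$ be $I/n$ plus the pilot sample covariance within cubes of side about $n^{-1/(4d+4)}$. There are $O(n^{1/4})$ cubes, and w.p.a.1 each contains at least $cn^{3/4}/\log n$ observations. Chebyshev's inequality with the fourth moment bound, a union bound, and equicontinuity of $\mu$ and $\Sigma$ give uniform consistency. $\square$
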